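\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=80pt]{geometry}
\usepackage{amssymb}
\numberwithin{equation}{section}
\addtocounter{section}{-1}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\val}{val}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\wt}{\widetilde}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{thm}[lem]{Theorem}
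\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lem]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{rem}[lem]{Remark}

\title{Equivariant resolutions of wildly ramified local models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that every local model has an equivariant semistable resolution after a finite extension of the base, with no restriction on the group, the parahoric level or the residue characteristic. We determine the extensions over which a log smooth resolution exists. Up to an unramified extension, we also prove Pappas' conjecture on regular resolutions for a class of groups which contains all absolutely simple ones, including cases where no log smooth resolution exists.
\end{abstract}
\maketitle

\section{Introduction}
Let $F$ be a complete discretely valued field of characteristic $0$ whose residue field $k$ is algebraically closed of characteristic $p>0$. Let $G$ be a connected reductive $F$-group, $\cG$ a parahoric model of $G$, and $\mu$ a conjugacy class of minuscule coweights with reflex field $E$. The local model $M$ of this triple is a flat projective $\cO_E$-scheme with reduced special fiber and with an action of $\cG$, see \cite{AGLR,GL}. Its generic fiber is the variety $Y$ of parabolic subgroups of type $\mu$. Its special fiber is a union of affine Schubert varieties.

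In \cite{Ri}, Richarz resolves twisted affine Schubert varieties equivariantly, and asks whether an explicit modification of certain ramified unitary local models is semistable. The problem behind this question is to resolve $M$ itself. For a finite extension $E'/E$, a \emph{modification over $E'$} is a $\cG$-equivariant projective morphism $\wt M\to M\otimes\cO_{E'}$, with $\wt M$ normal and flat, which is an isomorphism on generic fibers. We give $\wt M$ the log structure defined by its special fiber.

\begin{thm}\label{A}
For a finite extension $E'/E$ the following are equivalent.\\
\emph{(i)} $M$ has a log smooth modification over $E'$.\\
\emph{(ii)} The wild inertia group of $E'$ acts trivially on $H^*(Y_{\bar F},\mathbb{Q}_\ell)$, where $\ell\neq p$.\\
\emph{(iii)} The wild inertia group of $E'$ acts trivially on the Weyl orbit of $\mu$ in the coweight lattice of $G_{\ad}$.
\end{thm}

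\begin{cor}\label{ss}
Every local model has a semistable modification over a finite extension of $E$.
\end{cor}

Pappas' conjecture (\cite{Pa}, in the form \cite[Conj.~1.1]{YZZ2}) predicts a regular modification over $E$ itself whose special fiber is supported on a simple normal crossings divisor. When (iii) fails for $E$, such a modification cannot be log smooth, and we have to resolve a quotient by wild inertia. Write $G_{\ad}$ as a product of groups $\Res_{K/F}G'$ with $G'$ absolutely simple, and for each factor let $K'/K$ be the splitting field of $G'$.

\begin{thm}\label{B}
Suppose that every factor of $G_{\ad}$ either satisfies \emph{(iii)} over $E$ or has $p^2\nmid[K':F]$. Then $M$ has a regular modification over $E$ whose special fiber is supported on a simple normal crossings divisor. In particular this holds, for every $p$, whenever $G_{\ad}$ is absolutely simple.
\end{thm}

For example, let $G$ be a ramified unitary group of signature $(r,s)$ with any parahoric level, and let $p=2$. If $r\neq s$, there is a log smooth modification over $E$. If $r=s\geq2$ there is none, but there is a regular one. Pappas' conjecture remains open for the groups excluded in Theorem \ref{B}. For fields with finite residue field our results hold after a finite unramified extension.

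\begin{rem}
Earlier resolutions come from explicit equations. They include those of Genestier \cite{Ge}, Faltings \cite{Fa} and G\"ortz \cite{Go} in small rank or for short lattice chains, and that of Kr\"amer \cite{Kr} in signature $(n-1,1)$. The closest results are those of Yang, Zachos and Zhao \cite{YZZ1,YZZ2}. They obtain potentially semistable, respectively regular, modifications for several series of classical groups with maximal parahoric level and $p>2$.
\end{rem}

\begin{cor}\label{Sh}
Let $\mathcal{M}$ be the integral model constructed in \cite{KPZ} of a Shimura variety of abelian type with parahoric level at $p>2$. After a finite extension of the base, $\mathcal{M}$ has a semistable blow-up with center in the special fiber. Under the hypothesis of Theorem \ref{B}, it has a regular such blow-up, with normal crossings special fiber, after a finite unramified extension.
\end{cor}

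The second assertion applies to Hilbert--Siegel varieties as soon as no ramification index of the totally real field at $p$ is divisible by $p^2$.

We outline the proofs. Up to normalization, $M$ lies in an affine Grassmannian of a split group, with one leg for each embedding of $K'$. Rescaling the discs around the legs connects $M$ to a smooth model of $Y$ through a chain of $\Gm$-equivariant families over a node. In \S1 we transport resolutions along such a family. This requires that the central fiber consist of finitely many separable orbits. In the wild case the acting group degenerates to a pseudo-reductive one, and we prove the required property in \S\S2--3 by comparing degrees with a Kummer cover. Theorem \ref{A} follows in \S4. In \S5 we show that a toric blow-up makes the Galois equivalence relation flat, so that log regularity descends.

Several ingredients are borrowed. Contracting slices to Schubert cells go back to Kazhdan and Lusztig \cite{KL}, and we present weighted blow-ups as W\l odarczyk does \cite{Wl}. Proposition \ref{transport} is related to the smoothness of spaces of broken orbits, cf.\ \cite{OS}. Lemma \ref{coarse} is a form of the torification of Abramovich, de Jong and Temkin \cite{AdJ,AT}. Kummer covers with inseparable reduction were used for twisted affine Grassmannians by Louren\c{c}o \cite{Lo}. For groups of order $p$, the descent in \S5 is close to the criterion of Kir\'aly and L\"utkebohmert \cite{KiLu}.

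\begin{notation}
$O$ is a complete discrete valuation ring with uniformizer $\varpi$ and residue field $k$. The subscript $\eta$ means that $\varpi$ is inverted. We put $N=\Spec O[s,s']/(ss'-\varpi)$. The action $\lambda(s,s')=(\lambda s,\lambda^{-1}s')$ of $\Gm$ is called the \emph{rotation}. The fiber of an $N$-scheme $\cX$ over $s=s'=0$ is written $\cX_0$. For log regularity we refer to \cite{Ka,Ni}.
\end{notation}

\section{Weighted blow-ups along a flow}
We first define the resolutions to be used and show how to transport them along a family over $N$. We then pass to the quotient by the torus which they carry.

A \emph{monomial} in $\tau_1,\dots,\tau_r$ is an expression $\varpi^a\tau^b$ with $(a,b)\in\bZ\times\bZ^r$. A \emph{toric scheme} is the spectrum of the $O$-span of a finitely generated saturated monoid of monomials which contains $\varpi$, and which contains all monomials once $\varpi$ is inverted. It is normal and log smooth over $O$, with generic fiber $\Gm^r$.

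\begin{definition}
Let $P$ be an $O$-scheme of finite type. A \emph{torus modification} of $P$ is a $P$-scheme $W$ with an action of $\Theta=\Gm^r$ and an identification $W_\eta=P_\eta\times\Theta$. We require that $[W/\Theta]$ be proper over $P$ with finite stabilizers, and that some character of $\Theta$ define a relatively ample bundle on its coarse space. It is \emph{equivariant} for a group acting on $P$ if the action on the first factor of $W_\eta$ extends to $W$.

Let $X\subset P$ be closed and $O$-flat with $X_\eta$ smooth. Its \emph{transform} $\wt X$ is the normalization of the closure of $X_\eta\times\Theta$ in $W$. We say that $W$ \emph{resolves} $X$ if the projection to $\Theta$ extends to a smooth morphism from $\wt X$ to a toric scheme $B$, and $\wt X\to W\times B$ is unramified.

If a group scheme $A$ acts on $P$, the triple $(P,X,A)$ is \emph{resolvable} if an $A$-equivariant torus modification resolves $X$. The group $A$ need not preserve $X$.
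\end{definition}

\begin{definition}\label{cob}
A \emph{cobordism} consists of the following.
\begin{itemize}
\item A smooth affine $N$-group $\cA$ with a lift of the rotation, and a projective $N$-scheme $\cP$ with an ample line bundle $\cL$, on which $\cA\rtimes\Gm$ acts.
\item A split torus $S\subset\cA$ fixed by the rotation, and a cocharacter $\gamma$ of $\bT=S\times\Gm$ with second component $m>0$.
\item A $\bT$-stable closed $O$-flat subscheme $\cX\subset\cP$ with $\cX_\eta$ smooth over $N_\eta$.
\end{itemize}
A function $f$ has \emph{degree} $n$ if $f(\gamma(\tau)z)=\tau^nf(z)$. We impose two conditions.

\smallskip\noindent
(C1) The map $(g,\tau)\mapsto\gamma(\tau)^{-1}g\gamma(\tau)$ extends to a morphism $\Spec\cO(\cA)[\tau,s\tau^{-m}]\to\cA$.

\smallskip\noindent
(C2) For every $\bT$-fixed $w\in\cX_0(k)$ there are an affine space $\bA^d_N$ with a linear action of $\gamma$ and an equivariant map $u:\bA^d_N\to\cA$, with $u(0)=1$, whose values stabilize $\cX$. The map $\xi\mapsto u(\xi)w$ is unramified at $0$. In a $\gamma$-stable affine neighborhood of $w$ in $\cX_0$, the zero locus of the functions of positive degree has dimension at most $d$ at $w$.

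\smallskip\noindent
The fibers of $(\cP,\cX,\cA)$ over $s'=1$ and over $s=1$ are the \emph{source} and the \emph{target}.
\end{definition}

\begin{lem}\label{slice}
Let $u(\xi)$, $\xi\in\bA^d$, be a family of automorphisms of a scheme $X$ of finite type over $O$, with $u(0)=1$. Let $f_1,\dots,f_d$ be functions vanishing at $w\in X(k)$ such that the $f_i(u(\xi)w)$ are local coordinates on $\bA^d_k$ at $0$, and let $\cS$ be their zero scheme. Then $\psi:\bA^d\times\cS\to X$, $(\xi,z)\mapsto u(\xi)z$, is \'etale at $(0,w)$.
\end{lem}
\begin{proof}
As an $X$-scheme, the source is defined in $\bA^d\times X$ by the $d$ equations $f_i(u(\xi)^{-1}z)=0$. Apply the Jacobian criterion.
\end{proof}

\begin{prop}\label{transport}
If the target of a cobordism is resolvable, then so is its source.
\end{prop}
\begin{proof}
\emph{Step 1: the blow-ups.} We may assume $\cL$ very ample. Write $H^0(\cP,\cL)=\bigoplus V_n$ according to degree, and let $J_n$ be the ideal such that $J_n\cL$ is generated by the sections of degree at least $n$.

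This ideal is $\cA$-stable. Indeed, let $f\in V_n$, let $g$ be the universal point of $\cA$, and put $g'=\gamma(\tau)^{-1}g\gamma(\tau)$. By (C1) we have $g'^*f=\sum c_if_i$ with $f_i\in V_{n_i}$ and $c_i\in\cO(\cA)[\tau,s\tau^{-m}]$. Pulling back by $\gamma(\tau)^{-1}$ gives $\tau^{-n}g^*f=\sum c_i\tau^{-n_i}f_i$. The coefficient of $\tau^{-n}$ on the right is a combination of sections $s^lf_i$ with $ml+n_i\geq n$.

Let $\cP_j$ be the complement of $V(J_j)$ and $Z_j=\cP_j\setminus\cP_{j+1}$. Then $\cP_j=\cP$ for $j\ll0$ and $\cP_j=\{s\neq0\}$ for $j\gg0$. Let $\cP_j^+$ be the open subscheme of
\[
\Spec_{\cP_j}\cO[\tau,\ J_{j+n}\tau^{-n}\ (n>0)]
\]
on which the $J_{j+n}\tau^{-n}$ do not all vanish. Its quotient stack by the scaling of $\tau$ is a weighted blow-up of $\cP_j$ along $Z_j$. Over $\cP_{j+1}$ the function $\tau$ is invertible, and over $Z_j$ it vanishes.

The set $Z_j$ is covered by the open sets $\{f\neq0\}=\Spec R$ with $f\in V_j$. There $Z_j$ is the zero locus of the functions of positive degree, and the algebra above is generated over $R[\tau]$ by the $\tau^{-\deg h}h$ with $h\in R$ homogeneous. Hence $(z,\tau)\mapsto\gamma(\tau)^{-1}z$ extends to a morphism
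\[
a:\cP_j^+\longrightarrow\cP_{j+1},
\]
and $\cP_j^+\to\cP_j\times\bA^1\times\cP_{j+1}$ is an immersion.

\emph{Step 2: the modification.} Let $W'$ resolve the target $(P',X',A')$, with toric scheme $B'$. The rotation identifies $\cP_j$ with $\Gm\times P'$ for $j\gg0$. Starting from $\Gm\times W'$ for one such index, define by descending induction
\[
W_j=\cP_j^+\times_{a,\cP_{j+1}}W_{j+1}.
\]
An element $g\in\cA$ acts by $(g,\gamma(\tau)^{-1}g\gamma(\tau))$, which makes sense by (C1). The rotation acts diagonally. The torus acquires a new factor $\Gm$, in which $\lambda$ multiplies $\tau$ by $\lambda$ and acts on $W_{j+1}$ by $\gamma(\lambda)^{-1}$. Thus $W_j$ is an $\cA\rtimes\Gm$-equivariant torus modification of $\cP_j$. Let $\wt\cX_j$ be the transform of $\cX\cap\cP_j$.

We also define toric schemes $B_j$ over $N$, whose coordinates are $s'$ and those of the torus. We start from $\Gm\times B'$. The monoid of $B_j$ is the saturation of the monoid generated by $\tau$, by $s'$, and by that of $B_{j+1}$ with $s'$ replaced by $\tau^ms'$. Since $\wt\cX_j$ is normal, it maps to $B_j$. We claim:
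\begin{equation}\label{claim}
\wt\cX_j\to B_j\ \text{ is smooth, and }\ \wt\cX_j\to W_j\times B_j\ \text{ is unramified.}
\end{equation}
For $j\ll0$ this proves the proposition, because over $s'\neq0$ the rotation identifies everything with the product of $\Gm$ and the fiber over $s'=1$.

\emph{Step 3: proof of \eqref{claim}.} Assume the claim for $j+1$. The locus in $\cX\cap\cP_j$ over which it fails is $\bT$-stable, and it is closed by properness. It lies in $Z_j$, since over $\cP_{j+1}$ we have only taken a product with $\Gm$. For $z\in Z_j$ the limit of $\gamma(\tau)^{-1}z$ as $\tau\to0$ exists in $Z_j$. The $\gamma$-fixed points of $Z_j$ form a projective $k$-scheme, being the fixed points at which $\cL$ has a given weight. By Borel's fixed point theorem it suffices to prove \eqref{claim} over a $\bT$-fixed point $w\in Z_j\cap\cX_0$.

Take $u$ as in (C2), and apply Lemma \ref{slice} with homogeneous functions $f_i$ on a $\gamma$-stable affine neighborhood of $w$. After inverting a function of degree $0$, we may assume that $\psi$ is \'etale along $0\times\cS$. As $Z_j$ is $\cA$-stable, the dimension bound in (C2) shows that $w$ is an isolated point of $Z_j\cap\cS_0$.

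Since $\cA$ acts on $W_i$, the pullback of $\wt\cX_i$ to the \'etale locus of $\psi$ is the restriction of $\bA^d\times\wt\cS_i$, for $i=j,j+1$. So \eqref{claim} holds for $\wt\cS_{j+1}$, and it remains to prove it for $\wt\cS_j$ over $w$. As $\cS$ is $\gamma$-stable, $a$ induces
\[
b:\wt\cS_j\longrightarrow\wt\cS_{j+1}\times_{B_{j+1}}B_j.
\]
This is an isomorphism on generic fibers. Its target is smooth over $B_j$, hence normal. On the fiber of $b$ through a point over $w$ we have $\tau=s'=0$, so this fiber maps to $Z_j\cap\cS_0$. That map is quasi-finite, because $W_j\to\cP_j\times\bA^1\times W_{j+1}$ is an immersion. Hence $b$ is quasi-finite at all points over $w$. By Zariski's main theorem it is an open immersion near them, and \eqref{claim} follows.
\end{proof}

\begin{rem}\label{chain}
(i) The construction uses only $\cL$, $\gamma$, the rotation and $W'$. A semilinear automorphism of $\cP$ which fixes $s'$ and respects these data therefore lifts to the modification.

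(ii) A point of the modification gives points $z_j\in\cP_j$, coordinates $\tau_j$ and a point of $W'$, and this defines an immersion. If $\tau_j\neq0$, then $z_{j+1}=\gamma(\tau_j)^{-1}z_j$. If $\tau_j=0$, the description of $a$ shows that the closures of the $\gamma$-orbits of $z_j$ and $z_{j+1}$ meet. The value of $s$ at the last point is the monomial $\varpi\prod\tau_j^{-m}$, which is therefore a unit.
\end{rem}

\begin{lem}\label{coarse}
Let $\Theta$ act with finite stabilizers on a flat $O$-scheme $Z$ of finite type, with affine quotient map $Z\to\bar Z$ and with $Z_\eta=\bar Z_\eta\times\Theta$. Suppose that $Z$ is log regular, with Zariski local charts consisting of eigenfunctions. Then there is a canonical ideal on $\bar Z$, trivial on the generic fiber, whose normalized blow-up is log regular. If the projection to $\Theta$ extends to a smooth morphism from $Z$ to a toric scheme, the blow-up is log smooth.
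\end{lem}
\begin{proof}
Write $\cO_Z=\bigoplus\cO_\kappa$ according to the characters of $\Theta$, and let $l$ kill all stabilizers. The ideal $\cO_\kappa\cO_{-\kappa}$ of $\bar Z$ depends only on $\kappa$ modulo $l$. Let $\mathfrak a$ be the product of these finitely many ideals.

Let $R_0$ be the henselian local ring at a point of $\bar Z(k)$, let $R=\bigoplus R_\kappa$ be the coordinate ring of $Z$ over it, and let $\mathfrak n$ be the ideal of the closed orbit. Choose eigenfunctions $x_1,\dots,x_n$ which form a regular system of equations for the orbit in its log stratum. Adjoin them freely to a chart, together with invertible eigenfunctions generating $R/\mathfrak n$. This gives a chart $\Pi$ for a larger log regular structure, for which the orbit is a stratum. We have $R=R_0[\Pi]+\mathfrak n^i$ for all $i$, and $\mathfrak n$ is the radical of $\mathfrak m_{R_0}R$. Nakayama's lemma gives
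\begin{equation}\label{gen}
R_\kappa=R_0\,\Pi_\kappa,
\end{equation}
where $\Pi_\kappa$ is the set of elements of weight $\kappa$. Thus $\mathfrak m_{R_0}$ is generated by the non-units of $\Pi_0$. Since the stabilizer is finite, $\dim R_0$ is the rank of $\Pi_0$ modulo units. So $R_0$ is log regular for the chart $\Pi_0$.

If $Z$ is smooth over a toric scheme $B$, we take for the $x_i$ eigenfunctions which are \'etale coordinates over $B$ instead. The resulting map is \'etale on orbits. After adjoining roots of order prime to $p$ of invertible elements of $\Pi$, it is an isomorphism on the closed orbit. The same argument gives \eqref{gen}, and shows that $\Spec R_0$ is unramified over the normal scheme defined by $\Pi_0$. Being dominant, this map is \'etale. As $\varpi$ is not a $p$-th power in $\Pi_0^{\rm gp}$, the ring $R_0$ is log smooth for $\Pi_0$.

By \eqref{gen} the normalized blow-up of $\mathfrak a$ is a log blow-up for $\Pi_0$. It remains to remove the horizontal divisors $x_i=0$ from its log structure. Let $\nu_i$ be the corresponding ray, consider a cone of the subdivision containing $\nu_i$, and let $\kappa$ be the weight of $x_i$. On the chart of this cone, $\cO_\kappa$ is generated by some $x'\in\Pi_\kappa$. We have $\nu_i(x')=0$, because $\mathfrak a$ is trivial on the generic fiber.

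The automorphisms $x_i\mapsto x_i+cx'$ of $k[\Pi]$ preserve weights. Hence they preserve the monomial ideal defining our subdivision and, by connectedness, each of its Rees valuations. This gives $\nu(x_i)\leq\nu(x')$ for every new ray $\nu$. For the old rays other than $\nu_i$ the same inequality is trivial. But $x_i/x'$ is regular on the chart. So it has order $1$ along $\nu_i$ and order $0$ along the other rays of the cone, and it generates a direct factor $\mathbb N$ of the monoid. Omitting this factor preserves log regularity and log smoothness.
\end{proof}

\section{Schubert varieties over a node}
We attach a cobordism to a finite set of points of a disc which is permuted by a group of diagram automorphisms. The group need not act on the disc itself.

Let $H$ be a pinned split group over $W(k)$, either simple adjoint or $\GL_n$, with maximal torus $T$ and Lie algebra $\mathfrak h$. For $y\in X_*(T)_{\mathbb Q}$ let $\cH_y$ be the smooth affine group scheme over $W(k)[v]$ of \cite{PZ}. It has connected fibers, equals $H$ for $v\neq0$, and has a big cell formed by $T$ and the root groups $x_\alpha(v^{\lceil-\alpha(y)\rceil}\,\cdot\,)$. We write $Y_\nu$ for the flag variety of $H$ attached to a minuscule coweight $\nu$.

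\begin{definition}\label{datum}
A \emph{disc datum} over $O$ consists of the following.

\noindent(a) A finite group $\Delta$ acting on $H$ by pinned automorphisms, and a character $\chi:\Delta\to k^\times$ whose kernel is a $p$-group. Either $\Delta$ is cyclic, or it is $\mathfrak S_3$ acting faithfully. The action is trivial if $H$ is $\GL_n$ or of type $A_{2l}$.

\noindent(b) A non-empty finite free $\Delta$-set $I$, distinct \emph{legs} $r_i\in\varpi O$ for $i\in I$, and dominant minuscule coweights $\mu_i$ with $\mu_{\delta i}=\delta\mu_i$.

\noindent(c) Polynomials $\phi_\delta\in O[v]$ with $\phi_\delta(r_i)=r_{\delta^{-1}i}$ and $\phi_\delta'(0)\equiv\chi(\delta)$ modulo $\varpi$.

\noindent(d) A $\Delta$-invariant point $y$. If $y\neq0$ we require $r_i\neq0$ and $\phi_\delta(0)=0$.
\end{definition}

Given a disc datum, let $D\subset\bA^1_N$ be the divisor of $Q=\prod(v-r_i/s')$. From now on $\phi_\delta$ stands for $\phi_\delta(s'v)/s'$. Both $Q$ and $\phi_\delta$ have coefficients in $\cO(N)$, and over the origin they become $v^{|I|}$ and $\chi(\delta)v$.

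Let $\Gr$ classify $\cH_y$-torsors on $\bA^1_N$ trivialized off $D$, cf.\ \cite{Le}, \cite[\S3]{HR}. Then $\Gr_0$ is a partial affine flag variety of $H$ over $k(\!(v)\!)$, and $\Gr_\eta$ contains $N_\eta\times\prod_IY_{\mu_i}$. Let $\cP$ be the closure of the latter. It is proper, being the image of the convolution product of the global Schubert varieties of \cite{PZ}. Let $\cX$ be the closure of $N_\eta\times Y_I$, where
\[
Y_I=\{(z_i)\mid z_{\delta i}=\delta z_i\}\cong\prod_{I/\Delta}Y_{\mu_i}.
\]
Since the $\mu_i$ are minuscule, the positive loop group acts on $\cP$ through $\cA=\Res_{D/N}\cH_y$.

The torus $T\times\Gm$ acts by $g(v)\mapsto tg(\lambda^{-1}v)t^{-1}$. Let $S$ be the largest subtorus of $T$ fixed by $\Delta$. No root vanishes on $S$, so the fixed points of $\bT=S\times\Gm$ in $\Gr_0$ are those given by the Iwahori--Weyl group. Choose $m>0$ with $my$ integral, and put $\gamma(\tau)=(\tau^{-my},\tau^m)$. We call $n+\alpha(y)$ the \emph{depth} of the root vector $v^nX_\alpha$, and $n$ the depth of $v^n\operatorname{Lie}T$. Functions of positive degree are dual to tangent vectors of negative depth.

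Let $\cL$ be the product of the determinant line bundles of the Moy--Prasad lattices $\mathfrak h_{y,j/m}$ for $0\leq j<m$. It is ample on $\cP_0$, hence on $\cP$ by equivariance. A minuscule modification changes $\mathfrak h$ by the tangent and cotangent bundles of $Y_{\mu_i}$, so
\begin{equation}\label{degree}
\cL|_{Y_I}\cong\omega_{Y_I}^{-2m|\Delta|}.
\end{equation}

\begin{prop}\label{iscob}
These data form a cobordism.
\end{prop}

For (C1), consider $g(v)\mapsto\tau^{my}g(\tau^mv)\tau^{-my}$. It defines a rational map over $W(k)[\tau,v]$ from the pullback of $\cH_y$ under $v\mapsto\tau^mv$ to $\cH_y$. This map is regular on the big cell and where $\tau v\neq0$. The complement has codimension at least $2$ and the target is affine, so it is regular everywhere. Weil restriction gives (C1).

For (C2) we need root curves. Choose the $x_\alpha$ so that $\delta\circ x_\alpha=x_{\delta\alpha}$. Root groups in the same $\Delta$-orbit commute. Let $b$ run through the pairs $(\alpha,n)$, with $\alpha$ in a set of representatives for the orbits and $n$ divisible by the order of the stabilizer $\Delta_\alpha$. Put
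\[
X_b=\sum_{\delta\in\Delta/\Delta_\alpha}\chi(\delta)^nv^nX_{\delta\alpha}\ \in\ \mathfrak h\otimes k(\!(v)\!).
\]
These vectors have pairwise distinct $\bT$-weights, all non-trivial on $S$. If $b$ has non-negative depth, define $u_b:\bA^1_N\to\cA$ by
\[
u_b(\xi)=\prod_{\delta\in\Delta/\Delta_\alpha}x_{\delta\alpha}\Bigl(\xi\prod_{\delta'\in\delta\Delta_\alpha}\phi_{\delta'}^{\,n/|\Delta_\alpha|}\Bigr).
\]
Negative $n$ occur only if $y\neq0$, and then $\phi_\delta/v$ is a unit along $D$. The map $u_b$ is $\bT$-equivariant, and its derivative over the origin is a non-zero multiple of $X_b$. By (c), its values $g_i$ at the legs satisfy $g_{\delta i}=\delta g_i$. Therefore they stabilize $\cX$.

Call the datum \emph{linear} if $O$ has characteristic $0$, the group $\Delta$ is generated by an element $\theta$, and $\phi_{\theta^j}=\zeta^jv$ for a root of unity $\zeta$ of exact order $|\Delta|$.

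\begin{lem}\label{tangent}
Suppose that the datum is linear, and let $w\in\cX_0$ be $\bT$-fixed. Then the tangent space of $\cX_0$ at $w$ lies in the span of the vectors $X_bw$ and of the spaces $v^n\operatorname{Lie}T$ with $n<0$.
\end{lem}
\begin{proof}
The automorphism $\vartheta:g(v)\mapsto\theta(g(\zeta v))$ of $\Gr$ fixes $\cX_\eta$ pointwise, hence also $\cX$. So the set $\Psi$ of affine roots $(\alpha,n)$ occurring in the tangent space of $\Gr_0$ at $w$ is $\theta$-stable. Moreover $\vartheta$ fixes the lift of $w$ given by the Iwahori--Weyl group.

Let $R$ be an Artinian local ring over the origin of $N$, with residue field $k$. Order the roots so that the $\theta$-orbits are intervals. By induction on the length of $R$, every $R$-point of $\Gr$ lifting $w$ has a unique expression
\[
t\cdot\prod_\alpha x_\alpha\Bigl(\sum_{(\alpha,n)\in\Psi}c_{\alpha,n}v^n\Bigr)\cdot w,\qquad t\in X_*(T)\otimes(1+v^{-1}\mathfrak m_R[v^{-1}]),\quad c_{\alpha,n}\in\mathfrak m_R.
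\]
The automorphism $\vartheta$ preserves this form. Hence $c_{\theta\alpha,n}=\zeta^nc_{\alpha,n}$ in the completed local ring of $\cX$ at $w$. If the orbit of $\alpha$ has $l$ elements, then $(\zeta^{ln}-1)c_{\alpha,n}=0$. The ring is $O$-flat, so $c_{\alpha,n}=0$ unless $|\Delta_\alpha|$ divides $n$.
\end{proof}

To an arbitrary datum we attach a linear one, over $O'=W(k)[\zeta]$, with the same $H$, $y$ and $|\Delta|$. If $\Delta$ is cyclic with generator $\theta$, we keep $\Delta$ and choose $\zeta$ reducing to $\chi(\theta)$. If $\Delta=\mathfrak S_3$, then $p=3$, and we take $\bZ/6$ acting through the subgroup of order $3$. We keep the coweights attached to a set of representatives of $I/\Delta$, and take as legs any distinct elements $\zeta^jr$ with $r\in pW(k)$ non-zero.

Let $\cX'$ be the resulting family. The orbits on roots and the orders of their stabilizers have not changed. So $\cX_0$ and $\cX'_0$ lie in the same affine flag variety, with the same torus $\bT$, and with the same maps $u_b$ up to rescaling $\xi$.

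\begin{lem}\label{compare}
We have $\cX_0(k)\subset\cX'_0(k)$.
\end{lem}
\begin{proof}
Take a point of $N$ with values in a finite extension of $O$ which reduces to the origin, and let $X$ be the closure of $Y_I$ over it. By flatness, every point of $\cX_0(k)$ lies on such an $X$. Let $X'$ be any scheme obtained in this way from the linear datum. We show that the cycles $[X_k]$ and $[X'_k]$ are equal. They have the same degree by \eqref{degree}, so it suffices to show that $[X_k]\geq[X'_k]$.

Perturb $\gamma$ to a generic cocharacter $\gamma'$ of $\bT$ in a nearby direction. Then $\cX'_0$ is the union of the attractors $C_w$ of the $\bT$-fixed points under $\gamma'^{-1}$. By Lemma \ref{tangent}, the tangent space of $C_w$ at $w$ has a basis $X_{b_1}w,\dots,X_{b_d}w$ with the $b_i$ of non-negative depth. Put $u(\xi)=\prod u_{b_i}(\xi_i)$. The map $\xi\mapsto u(\xi)w$ is an equivariant map of cones $\bA^d\to C_w$ which is bijective on tangent spaces, hence an isomorphism. Every component of $X'_k$ is stable under the $u_b$. It is therefore the closure of a cell $C_w$ with $d=\dim Y_I$.

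Let $e_w$ be the number of $S$-fixed points of $Y_I$ which specialize to $w$. These fixed points are the families of Weyl conjugates $\nu_i$ of $\mu_i$, for $i\in I/\Delta$. Such a family specializes to $v^\lambda$ with $\lambda=\sum_i\sum_\delta\delta\nu_i$. Thus $e_w$ is the same for $X$ and $X'$.

We claim that in both cases $e_w$ is the multiplicity of $\overline{C_w}$ in the special fiber. If $w\notin X$, both numbers vanish. Otherwise apply Lemma \ref{slice} to $X$ and $u$, with $S$-eigenfunctions $f_i$. The local component of the slice at $w$ is finite and flat with \'etale generic fiber, and its degree is the multiplicity. Its generic points are fixed by the connected group $S$. Conversely, a fixed point specializing to $w$ lies on the slice, because the $f_i$ have non-trivial weights. The same argument applies to $X'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{iscob}]
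Let $w\in\cX_0$ be $\bT$-fixed. Let $u$ be the product of the $u_b$ with $b$ of non-negative depth and $X_bw\neq0$, and let $d$ be their number. The vectors $X_bw$ are independent, so $\xi\mapsto u(\xi)w$ is unramified at $0$. By Lemma \ref{tangent}, the zero scheme in $\cX'_0$ of the functions of positive degree has a tangent space of dimension at most $d$ at $w$. Lemma \ref{compare} gives (C2).
\end{proof}

\section{Ramified unitary groups in odd dimension}
These groups were excluded in Definition \ref{datum}. We now give the changes needed to include them.

Let $H=\GL_{2l+1}$ with basis $e_i$, $-l\leq i\leq l$, and let $\Delta$ have order $2$. Write $\bar v$ for the polynomial $\phi_\delta$ attached to its non-trivial element, and $\bar f(v)=f(\bar v)$. Let $\epsilon_i$ be the sign of $i$. Consider the sesquilinear form whose non-zero values on the basis are
\[
h(e_i,e_{-i})=\epsilon_i\quad(i\neq0),\qquad h(e_0,e_0)=v-\bar v.
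\]
A \emph{unitary disc datum} consists of legs and polynomials as before, of coweights $\mu_i$ which are dual to each other at conjugate legs, and of a point $y$ with $y_0=1/2$ and $y_{-i}=-y_i$ for $i\neq0$. Put $\Lambda_t=\bigoplus v^{\lceil t-y_i\rceil}O[v]e_i$. There are two variants.
\begin{itemize}
\item \emph{With level.} The legs are non-zero and $v$ divides $\bar v$. The space $\Gr$ classifies modifications of the chain $(\Lambda_t)_{t\in\mathbb R}$, whose stabilizer is $\cH_y$.
\item \emph{Without level.} We have $y_i=0$ for $i\neq0$, and $t$ runs only through $\bZ$. Thus $\Gr$ is the affine Grassmannian of $H$.
\end{itemize}
Define $\cP$ and $\cL$ as before, using in the second variant the lattices of $\mathfrak h$ at the origin of the apartment. Let $\cX$ be the closure of the locus where the modifications at conjugate legs are dual under $h$. It is stable under
\[
\bT=\{(t,\lambda)\mid t_it_{-i}=\lambda t_0^2\ \text{ for }i\neq0\}.
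\]
This torus contains $\gamma(\tau)=(\tau^{-my},\tau^m)$. We let $S$ be the kernel of $\bT\to\Gm$, and fix a splitting as the rotation.

Let $\cH$ be the unit group of the algebra with basis $v^{\lceil y_j-y_i\rceil}E_{ij}$, except that for $j=0\neq i$ the basis element is $(v-\bar v)v^{\lceil-y_i-1/2\rceil}E_{i0}$. This is a subalgebra of the endomorphisms of the chain, defined by a block triangularity condition modulo $(v-\bar v)/v$, respectively $v-\bar v$. Put $\cA=\Res_{D/N}\cH$. Each basis element is homogeneous of non-negative depth, which gives (C1).

The root elements of the unitary group of $h$ are
\begin{align*}
x_{ij}(f)&=1+fE_{ij}-\epsilon_i\epsilon_j\bar fE_{-j,-i}&&(i,j\neq0,\ i\neq\pm j),\\
x_i(f,g)&=1+fE_{0,-i}-\epsilon_i(v-\bar v)\bar fE_{i0}+(g-\epsilon_ivf\bar f)E_{i,-i}&&(i\neq0,\ g=\bar g).
\end{align*}
As root curves $u_b(\xi)$ we take $x_{ij}(\xi v^n)$, for one of each two pairs $(i,j)$ and $(-j,-i)$, together with $x_i(0,\xi(v\bar v)^n)$ and $x_i(\xi v^n,0)$. Let $X_b$ be the derivative of $u_b$ over the origin. If $b$ has non-negative depth, then $u_b$ takes values in $\cA$. These stabilize $\cX$, because the bar is an involution modulo $Q$.

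\begin{prop}\label{unitary}
A unitary disc datum defines a cobordism.
\end{prop}
\begin{proof}
Only Lemma \ref{tangent} needs a new proof. So let $\bar v=-v$, with $O$ of characteristic $0$. Then $q(z)=h(z,z)/2$ is the sum of $vz_0\bar z_0$ and the odd part of $\sum_{i>0}z_i\bar z_{-i}$. On $\cX_\eta$, and hence on $\cX$, the universal chain $(L_t)$ satisfies
\begin{equation}\label{forms}
h(L_t,L_{t'})\subset(v^{\lceil t+t'\rceil}),\qquad q(L_t)\subset(v^{\lceil2t\rceil}).
\end{equation}
At a fixed point $w\in\cX_0$ we have $L_t=\bigoplus v^{\lceil t-w_i\rceil}k[v]e_i$ with $\sum w_i=1/2$, because $L_t$ has the same volume as $\Lambda_t$. By \eqref{forms} we have $w_i+w_{-i}\leq0$ for $i\neq0$, and $w_0\leq1/2$. So all these are equalities.

A tangent vector at $w$ which is a $\bT$-eigenvector of non-trivial weight on $S$ is represented by a matrix of one of the forms
\[
v^n(cE_{ij}+c'E_{-j,-i}),\qquad cv^nE_{i,-i},\qquad cv^nE_{0,-i}+c'v^{n+1}E_{i0}.
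\]
Suppose that it is non-zero, and apply \eqref{forms} to the first order deformation. In the first case the pair $(e_j,e_{-i})$ gives $c'=-(-1)^n\epsilon_i\epsilon_jc$. In the second case the value of $q$ on the deformation of $e_{-i}$ forces $n$ to be even. In the third case either $v^{n+1}E_{i0}$ stabilizes the chain, or the pair $(e_0,e_{-i})$ gives $c'=-2(-1)^n\epsilon_ic$. In each case the vector is a multiple of some $X_bw$.
\end{proof}

\begin{rem}\label{parahoric}
Let $K'/K$ be a ramified quadratic extension with uniformizer $\pi$ and $\val\pi=1$. Substituting $\pi,\bar\pi$ for $v,\bar v$ gives the quasi-split group $U_{2l+1}$ over $K$. By parity, the $(i,-i)$-entry of $x_i(f,g)$ has valuation $\min(\val g,1+2\val f)$. If this is at least $-2y_i$, then $x_i(f,g)\in\cH(\cO_{K'})$. The converse holds even for $\cH_y(\cO_{K'})$. Up to a translation of the apartment, these are the conditions of \cite[4.2]{BT} for the root subgroups of the parahoric subgroup at $y$.
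\end{rem}

\section{Equivariant resolution of local models}
We now connect $M$ to a smooth model of $Y$ by a chain of cobordisms, and prove Theorem \ref{A}.

We use three facts from \cite{AGLR}. Local models are functorial in $(\cG,\mu)$ and depend, up to base change, only on the adjoint triple. The set $M(k)$ embeds functorially in $G(F)/\cG(\cO_F)$. For a Weil restriction of a split group, $M$ is the weak normalization of Levin's model \cite{Le}.

We may thus replace $G$ by $G_{\ad}$ and discard the factors on which $\mu$ is trivial. We assume that some factor remains. We then replace each factor of type $PU_{2l+1}$ by the group $U_{2l+1}$ of Remark \ref{parahoric}. At each pair of conjugate embeddings we lift $\mu$ to $(1^a,0^{2l+1-a})$ with $a\leq l$ and its dual, which does not change the reflex field. The map of parahoric group schemes is smooth and surjective, since the subtorus $t_0=1$ maps isomorphically to the adjoint torus. So equivariance for the new group implies equivariance for the parahoric model of $G_{\ad}$.

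Consider a factor $\Res_{K/F}G'$. Let $H$ be the split form of $G'$, let $\Delta=\Gal(K'/K)$ with its tame character $\chi$, and let $\pi$ be a uniformizer of $K'$. Since $\cO_{K'}=\cO_F[\pi]$, there are $\phi_\delta\in v\cO_F[v]$ with $\phi_\delta(\pi)=\delta\pi$. Let $I$ be the set of $F$-embeddings $\iota:K'\to\bar F$ at which $\mu$ is non-trivial. Put $\delta\iota=\iota\circ\delta^{-1}$ and $r_\iota=\iota(\pi)$. Choose the pinning so that the facet of $\cG$ lies in the standard apartment, and let $y$ be a rational point of this facet.

Let $L/E'$ be a finite Galois extension containing the legs of all factors. Put $O=\cO_L$ and $\Sigma=\Gal(L/E')$. Each factor gives a disc datum over $O$, with level in the unitary case. We use a common $m$ throughout. Let $(P,X,A)$ be the product of the sources of the associated cobordisms.

\begin{lem}\label{embed}
There is a homomorphism $\cG_O\to A$ through which $\cG$ acts on $X$, and $X$ has the same normalization as $M_O$.
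\end{lem}
\begin{proof}
We may consider one factor. By \cite[4.2]{BT} and Remark \ref{parahoric}, the groups $\cG(\cO_F)$ and $\cH_y(\cO_{K'})$ have the same intersection with each root group of $G$. The second also contains the bounded part of the maximal torus. So $G(F)\cap\cH_y(\cO_{K'})$ is a bounded group which contains $\cG(\cO_F)$ but no larger parahoric subgroup, and the index is finite.

By \cite[1.7]{BT} the inclusion extends to $\cG\to\cG_1=\Res_{\cO_{K'}/\cO_F}\cH_y$, and likewise with $\cH$ in the unitary case. Levin's model for $\cG_1$ is by definition the flat closure in the Grassmannian of $\cH_y$ along the minimal polynomial of $\pi$. Its base change to $O$ is $P$. By functoriality we get $M_O\to P$. This morphism is proper and has finite fibers, and it identifies the generic fiber of $M_O$ with $X_\eta$.
\end{proof}

\begin{prop}\label{tower}
The triple $(P,X,A)$ is resolvable. The modification can be chosen so that the actions of $\cG$ and $\Sigma$ on the first factor of $Y_L\times\Theta$ extend to $\wt X$, and so that some monomial $\varpi\tau^b$ is a unit on $\wt X$.
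\end{prop}
\begin{proof}
For $n\geq0$, a \emph{disc of stage $n$} is a congruence class modulo $\varpi^{n+1}$ of legs belonging to one factor. It is \emph{central} if it is the class of $0$. We take $c=0$ as the center of a central disc, and a leg $c$ as the center of any other disc. Its coordinate is $(v-c)/\varpi^n$.

The group $\Delta$ permutes the discs. Each disc, with its stabilizer and with the $\phi_\delta$ written in its coordinate, is a disc datum. A central disc keeps $y$. The others have $y=0$, or are unitary without level if the factor is as in \S3 and the stabilizer is non-trivial. Let $P^{(n)}$, $A^{(n)}$, $\cP^{(n)}$ and $\cA^{(n)}$ be the products over all discs of stage $n$ of the corresponding objects.

Over $s=1$ the legs of a disc become the $(r_\iota-c)/\varpi^{n+1}$. The divisor $D$ then decomposes according to the discs of stage $n+1$. So the fiber of $(\cP^{(n)},\cA^{(n)})$ over $s=1$ is $(P^{(n+1)},A^{(n+1)})$. Starting from $X^{(0)}=X$, let $\cX^{(n)}$ be the closure of the rotations of $X^{(n)}$, and let $X^{(n+1)}$ be its fiber over $s=1$.

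Suppose that $\delta$ carries one disc to another. The difference quotients of $\phi_\delta$ at the legs are units, so $\phi_\delta$ identifies the formal neighborhoods of the two divisors over $N$. Together with $\delta$ on $H$, or with duality for $h$ in the unitary case, this identifies the two factors of $(\cP^{(n)},\cA^{(n)})$. The scheme $\cX^{(n)}$ lies in the graph of these identifications, over the product of the schemes $\cX$ for a set of representative discs. We transport the tori $S$ and the root curves of the representatives along the identifications. Propositions \ref{iscob} and \ref{unitary} then show that we have a cobordism from stage $n$ to stage $n+1$.

For large $n$ every disc is non-central and has one leg. Then $X^{(n)}$ is a product of flag varieties over $O$, and the trivial modification resolves it. Proposition \ref{transport} gives the first assertion.

An element $\sigma\in\Sigma$ acts on stage $n$ by transport of structure. It acts on coefficients, permutes the discs, and makes an affine change of their coordinates. For unitary factors it also acts by a constant element of $T$ coming from the rotation, whose entries are powers of $\sigma\varpi/\varpi$. The change of coordinates has the form $v\mapsto\beta_1v+\beta_0$, with $\beta_1$ a power of $\sigma\varpi/\varpi$ and $\beta_0\in\varpi O$, and $\beta_0=0$ on central discs. Replacing $\beta_0$ by $\beta_0/s'$ extends $\sigma$ to $\cP^{(n)}$, compatibly with $\cL$, $\gamma$ and the rotation. The remaining assertions follow from Remark \ref{chain} and Lemma \ref{embed}.
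\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
The implication (i)$\Rightarrow$(ii) holds for every proper log smooth scheme \cite{Na}. The Schubert classes form a basis of the cohomology which inertia permutes as it permutes the Weyl orbit. So (ii) and (iii) are equivalent.

Assume (iii). The Weyl orbit spans the coweight spaces of the geometric factors on which $\mu$ is non-trivial. Hence wild inertia fixes their Dynkin diagrams pointwise, and thus fixes all legs. We may therefore take $L/E'$ tame, with $\varpi^{|\Sigma|}\in E'$.

Let $\wt X\to B$ be as in Proposition \ref{tower}, and invert $\varpi\tau^b$ on $B$. Then $\Sigma$ acts freely on $B$. So $\wt X/\Sigma$ is smooth over the toric $\cO_{E'}$-scheme $B/\Sigma$. Lemma \ref{coarse} gives a log smooth model of $Y_{E'}$, which is projective over $M\otimes\cO_{E'}$ by Lemma \ref{embed}. The ideal blown up is $\cG$-stable, because $\cG$ commutes with $\Theta$.
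\end{proof}

\begin{proof}[Proof of Corollary \ref{ss}]
Condition (iii) holds over a splitting field. By \cite{KKMS,Sa}, a quasi-compact log smooth scheme over a discrete valuation ring becomes semistable after a finite base change, normalization and a log blow-up. Such a blow-up is equivariant. Indeed, the sheaf of monoids modulo units is constant along the orbit maps of $\cG$, whose fibers are connected, and so are its coherent ideals.
\end{proof}

\section{Descent along wildly ramified extensions}
We prove Theorem \ref{B}. Take $E'=E$, and let $\wt X\to B$ be as in Proposition \ref{tower}.

Let $\mathcal R\subset\wt X\times_{\cO_E}\wt X$ be the reduced union of the graphs of the elements of $\Sigma$. Through the first projection, its structure sheaf is the subalgebra $\mathcal C\subset\prod_\Sigma\cO_{\wt X}$ generated by the elements $\hat f=(\sigma f)_\sigma$. Let $\mathfrak d\subset\cO_{\wt X}$ be the image of $\bigwedge^{|\Sigma|}\mathcal C$. This ideal is trivial on the generic fiber and stable under $\cG$, $\Theta$ and $\Sigma$.

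\begin{lem}\label{monomial}
Under the hypothesis of Theorem \ref{B}, the ideal $\mathfrak d$ is locally generated by monomials.
\end{lem}
\begin{proof}
Let $R$ be the completed local ring at a point of $\wt X(k)$, and let $\Gamma\subset\Sigma$ be the stabilizer of the point. As $\varpi\tau^b$ is a unit, $\Gamma$ lies in the wild inertia group. The algebra $\mathcal C\otimes R$ is a product of copies of the subalgebra $C\subset\operatorname{Map}(\Gamma,R)$ generated by the $\hat f$. It suffices to show that $C$ is generated over $R$ by functions of the form
\begin{equation}\label{form}
(\text{monomial})\cdot(\text{function }\Gamma\to L).
\end{equation}
Indeed, such functions then span $C$ as a module, and their determinants are constant multiples of monomials.

Let $C_0\subset C$ be generated by $\sigma\mapsto\sigma\varpi/\varpi$. It contains $\hat f$ for every function $f$ on $B$. By Remark \ref{chain}(ii), we have for each step $j$ of the construction and each disc a point $z_j$ with values in $R$. We view it in the affine Grassmannian over the space of all monic polynomials, which is defined over $W(k)$, and put $\hat z_j=(\sigma z_j)_{\sigma\in\Gamma}$. Since $\wt X\to W\times B$ is unramified, $C$ is the smallest $C_0$-algebra over which all the $\hat z_j$ are defined.

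If the disc has stage $n$ and center $c$, the coordinate used at $z_j$ is $(v-c)/\rho_j$ with $\rho_j=\varpi^ns'(z_j)$. Here $\rho_j$ is a monomial, and it divides $\rho_{j+1}$ in $R$. If $\Gamma$ stabilizes the disc, then $\sigma z_j$ is obtained from $z_j$ by the translation by
\[
\varepsilon_j(\sigma)=(\sigma c-c)/\rho_j
\]
(up to sign), followed by an element of $(T\times\Gm)(C_0)$. So $\hat z_j$ is defined over $C_0[\varepsilon_j]$. In particular, a disc whose center is fixed by wild inertia contributes nothing beyond $C_0$.

Let $\mathfrak o$ be a non-trivial orbit of legs under wild inertia. Two legs can lie in the same non-central disc only if they are conjugate under the wild inertia group of $F$. The size of such a class is the $p$-part of $[K':F]$. By hypothesis $\mathfrak o$ is therefore a full class, with $p$ elements. After leaving the central disc it forms a disc by itself, for which we keep one center $c$. It then breaks up into $p$ discs with one leg, whose families are constant and contribute nothing new. Since $\mu$ is defined over $E$, all legs in $\mathfrak o$ carry the same coweight $\nu$. In particular this disc is not unitary, and $\gamma$ acts on it by rotation.

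For this disc, let $\cP^\circ\subset\cP$ be the open set of points lying in the largest Schubert cell of their fiber. It is the orbit of the section $Q^\nu$, and
\[
\cP^\circ=\Res_{D/N}Y_\nu.
\]
The isomorphism sends a modified adjoint lattice to the image in $\mathfrak h\otimes\cO_D$ of its intersection with the standard one. If $z_j\in\cP^\circ(R)$, then $z_{j+1}$ is obtained from the map $z_j:D\to Y_\nu$ by rescaling the coordinate. So it lies in $\cP^\circ(R)$ and contributes nothing new. The first point for this disc is determined by the last point for the central disc. Hence there is no contribution at all if every $z_j$ lies in $\cP^\circ$.

Otherwise let $j$ be the last index with $z_j\notin\cP^\circ(R)$. It is not the final index for the disc, since at that index the legs are distinct. We have $\tau_j=0$ at the closed point, and the whole contribution of $\mathfrak o$ lies in $C_0[\varepsilon_{j+1}]$. As $\varepsilon_{j+1}$ has the form \eqref{form}, it remains to show that $\varepsilon_{j+1}\in C$.

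Let $x:D_k\to Y_\nu$ be the reduction of $z_{j+1}$. It is not constant. Indeed, the constant maps form a closed $\gamma$-stable subset of $\cP$ contained in $\cP^\circ$, and Remark \ref{chain}(ii) would give $z_j\in\cP^\circ$. Now there are two cases.

If $D_k$ consists of $p$ distinct points, an element of $\Gamma$ permuting them non-trivially would force $x$ to be constant. So $\varepsilon_{j+1}=0$.

Otherwise $D_k\cong\Spec k[v]/v^p$, and $\varepsilon_{j+1}$ has values in $\mathfrak m_R$. A non-constant element of $k[v]/v^p$ has non-zero derivative. Hence the orbit map of $z_{j+1}$ under translations is unramified at $0$. The translation parameter is then a power series over $R$ in the coordinates of the translated point. Therefore $\varepsilon_{j+1}\in C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $Z$ be the normalized blow-up of $\mathfrak d$. By Lemma \ref{monomial} it is locally the pullback of a toric blow-up of $B$. So it is log smooth, and its local rings are generated by those of $\wt X$ and by monomials.

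For a monomial $f$, the function $\hat f/f$ is a power of the unit $\sigma\mapsto\sigma\varpi/\varpi$ of $\mathcal C$. Hence the analogue of $\mathcal C$ for $Z$ is the image of $\mathcal C\otimes\cO_Z$ in $\prod_\Sigma\cO_Z$. Its ideal of maximal minors is invertible, so it is locally free by Cramer's rule. Thus the union of the graphs in $Z\times Z$ is finite and flat over $Z$. It is an equivalence relation, since this holds on the schematically dense generic fiber. By \cite[Exp.~V, Thm.~4.1]{SGA3}, the morphism $Z\to Z/\Sigma$ is finite and faithfully flat.

Modulo the unit $\varpi\tau^b$, every monomial is a monomial in the $\tau_j$ alone, and these are $\Sigma$-invariant. So $Z$ has charts which come from $Z/\Sigma$. Regularity of the log strata descends along flat morphisms, and their codimensions are unchanged. Therefore $Z/\Sigma$ is log regular, with charts consisting of $\Theta$-eigenfunctions.

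Lemma \ref{coarse} now gives a log regular modification of $M$ over $E$. By \cite{Ni}, a log blow-up makes it regular with simple normal crossings boundary. This blow-up is equivariant, as in the proof of Corollary \ref{ss}. Finally, if $G_{\ad}$ is absolutely simple, then $[K':F]$ divides $6$.
\end{proof}

\begin{rem}
The hypothesis $p^2\nmid[K':F]$ is used only in Lemma \ref{monomial}. For a larger orbit of legs the map $x$ may be a non-constant function of $v^p$, and the last step of the proof fails.
\end{rem}

\section{Applications to Shimura varieties}
It remains to transfer the modifications along the local model diagram.

\begin{proof}[Proof of Corollary \ref{Sh}]
We apply the results above with $F=\breve{\mathbb Q}_p$. Each modification that we constructed carries a relatively ample line bundle which is trivial on the generic fiber. We may write it as $\cO(-D')$ with $D'$ effective and vertical. The divisor $D'$ is stable under the parahoric model $\cG_{\ad}$ of $G_{\ad}$, whose fibers are connected. The scheme $M\otimes\cO_{E'}$ is normal. So the modification is the blow-up of a $\cG_{\ad}$-stable ideal containing a power of $p$, namely the direct image of $\cO(-nD')$ for large $n$. Such an ideal descends to a finite extension of the completed reflex field, which can be taken unramified if $E'=E$.

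By the main theorem of \cite{KPZ} and its corollary in \S1.1 there, $\mathcal M$ has a smooth morphism to $[\cG_{\ad}\backslash M]$. The blow-up of $\mathcal M$ in the pullback of the ideal is smoothly equivalent to the modification of $M$. Corollary \ref{ss} and Theorem \ref{B} give the two assertions.
\end{proof}

\end{document}
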